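\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{tikz-cd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\M}{\mathbb{M}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dft}{def}

\begin{document}

\title[Exactly Two Tensor Norms]{Pairs of $C^*$-algebras Admitting Exactly Two Tensor Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{46L06; 46L05; 46L10}

\keywords{Tensor norms, RFD, Projective, Property (T)}

\begin{abstract}
We construct separable unital RFD $C^*$-algebras $A$ and $B$ whose algebraic tensor product carries exactly two $C^*$-norms. In fact, the kernel of $A\otimes_{\max}B\to A\otimes_{\min}B$ is the algebra of compact operators. Thus the theorem of Ozawa and Pisier, that a pair of von Neumann algebras has either one tensor norm or at least continuum many, fails for $C^*$-algebras. We deduce that the ideal lattice of every separable nuclear $C^*$-algebra occurs as a lattice of tensor norms, and we determine all possible numbers of tensor norms for separable pairs.
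\end{abstract}

\maketitle

\section{Introduction}

The algebraic tensor product $A\odot B$ of two $C^*$-algebras has a smallest and a largest $C^*$-norm, and many structural properties amount to the equality of the two. Recall that $(A,B)$ is called a {\it nuclear pair} if $A\odot B$ has only one $C^*$-norm.

The first non-nuclear pair, $A=B=C^*_r(\mathbb F_2)$, is due to Takesaki \cite{Ta}. For this pair Akemann and Ostrand \cite{AO} studied the norm given by the left and right regular representations, and showed that its completion is an extension of the minimal tensor product by the compact operators. Later Kirchberg \cite{K} characterized the weak expectation property (WEP) and the local lifting property (LLP) in terms of nuclear pairs, and Junge and Pisier \cite{JP} proved that $(B(\ell^2),B(\ell^2))$ is not a nuclear pair.

The known counts of norms on non-nuclear pairs are all large. Ozawa and Pisier \cite{OP} proved that for any two von Neumann algebras the number of $C^*$-norms is either $1$ or at least $2^{\aleph_0}$. Wiersma \cite{Wi} found $2^{\aleph_0}$ norms on $C^*_r(G_1)\odot C^*_r(G_2)$ and on $C^*(G_1)\odot C^*_r(G_2)$ whenever both groups contain $\mathbb F_2$. In particular, the norm of Akemann and Ostrand is one among continuum many.

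These results leave open whether the same dichotomy holds for all $C^*$-algebras. Can a non-nuclear pair have only finitely many norms? Must it even have a third one? To our knowledge, no pair with more than one and fewer than $2^{\aleph_0}$ norms has been found before.

In Section \ref{sec:two}, we construct separable, unital, residually finite-dimensional (RFD) $C^*$-algebras $A$ and $B$ with the WEP for which there is an exact sequence
$$0\to \mathbb K(\ell^2)\to A\otimes_{\max}B\to A\otimes_{\min}B\to 0$$
(Theorem \ref{main}). So $A\odot B$ has exactly two $C^*$-norms. Exactly one irreducible representation of $A\otimes_{\max}B$ fails to be a limit of finite-dimensional ones.

In Section \ref{sec:count}, we deduce that the ideal lattice of any separable nuclear $C^*$-algebra is realized by the norms on some pair (Theorem \ref{lattice}). Consequently, the possible numbers of norms for a separable pair are exactly $1,2,3,\ldots,\aleph_0$ and $2^{\aleph_0}$ (Corollary \ref{count}).

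One step, the proof of Theorem \ref{cover}, adapts a lifting argument of Courtney and Shulman \cite{CS}. They prescribe the norms of an element in finite-dimensional representations by lifting an AF-telescope, which is projective by \cite{LP}, through a surjection. The lift cannot increase the norm, and the surjection keeps it from dropping. AF-telescopes are nuclear, so they cannot tell tensor norms apart. In Section \ref{sec:cover} we lift instead into the projective algebras that approximate a cone, and we repeat the lifting infinitely often. The resulting algebras allow us to turn a chosen family of representations of $A\odot B$ into limits of finite-dimensional ones. The spectral truncation used in \cite[Theorem 3.2]{CS} to make an element attain its norm also reappears, in Lemma \ref{expand}.

The representation that must be left out is the $L\Gamma$--$N$ bimodule $L^2(N)$, where $\Gamma=SL_3(\mathbb Z)$ and $N$ is a suitable II$_1$ factor containing $L\Gamma$. We isolate it by property (T), following an idea of Wassermann \cite{Wa}. Section \ref{sec:gap} provides the spectral gap needed for this. Together with Section \ref{sec:cover}, it takes care of every irreducible representation except the $L\Gamma$--$N$ bimodules of finite dimension over $N$. In Section \ref{sec:seq} we approximate all of these, other than $L^2(N)$, by explicit matrix models.

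\section{Preliminaries}\label{sec:prelim}

Ideals are closed and two-sided. On $\M_n$ we write $\Tr$ for the usual trace and $\tr$ for the normalized one. We put $\|x\|_2=\tr(x^*x)^{1/2}$, and $\|x\|_{\HS}=\Tr(x^*x)^{1/2}$ for square or rectangular $x$. The trace norm is $\|\cdot\|_1$.

\subsection{Tensor Norms}

Let
$$J(A,B)=\ker(A\otimes_{\max}B\to A\otimes_{\min}B).$$
Every $C^*$-norm on $A\odot B$ lies between the minimal and the maximal one. Hence taking the kernel of the map from $A\otimes_{\max}B$ to the completion gives an order-reversing bijection from the $C^*$-norms onto the ideals of $J(A,B)$. We call a representation of $A\otimes_{\max}B$, or a positive functional on it, {\it min-continuous} if it vanishes on $J(A,B)$.

\begin{lemma}\label{ideal}
Let $I$ be an ideal in $A$ such that $(I,B)$ is a nuclear pair. Then every irreducible representation of $A\otimes_{\max}B$ that is not min-continuous factors through $(A/I)\otimes_{\max}B$. In particular, if $(A/I,B)$ is also a nuclear pair, then so is $(A,B)$.
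\end{lemma}

\begin{proof}
The ideal $I\otimes_{\max}B$ maps injectively into $A\otimes_{\min}B$, so it has zero intersection with $J(A,B)$. An irreducible representation therefore vanishes on one of these two ideals. For the last statement, note that $(A/I)\otimes_{\min}B$ is a quotient of $A\otimes_{\min}B$.
\end{proof}

\subsection{The WEP and the LLP}\label{WEP}

Put $\mathcal C=C^*(\mathbb F_\infty)$. A $C^*$-algebra is {\it QWEP} if it is a quotient of one with the WEP. We use the following results of Kirchberg \cite{K}; see also \cite[Sections 3 and 4]{Oz} and \cite[Chapter 13]{BO}.

\begin{enumerate}
\item[(K1)] $A$ has the WEP iff $(A,\mathcal C)$ is a nuclear pair, and $A$ has the LLP iff $(A,B(\ell^2))$ is a nuclear pair. The algebra $\mathcal C$ has the LLP. If $A$ has the LLP and $B$ has the WEP, then $(A,B)$ is a nuclear pair.
\item[(K2)] A unital subalgebra $A$ of an injective $C^*$-algebra $\Pi$ has the WEP iff the inclusion $A\to A^{**}$ extends to a unital completely positive map $\Pi\to A^{**}$. Such a map is an $A$-bimodule map.
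\item[(K3)] Every separable subset of a $C^*$-algebra with the WEP lies in a separable subalgebra with the WEP.
\item[(K4)] Products of QWEP algebras are QWEP. If $\rho$ is a unital representation of a QWEP algebra $A$, then $\rho(A)'$ is QWEP.
\end{enumerate}

By (K1), both the WEP and the LLP pass to ideals, retracts and cones. By Lemma \ref{ideal}, they also pass to extensions.

\subsection{Projective $C^*$-algebras}

A $C^*$-algebra $P$ is {\it projective} if every $*$-homomorphism from $P$ to a quotient $B/I$ lifts to a $*$-homomorphism into $B$. A separable projective algebra is a quotient, and hence a retract, of an ideal in $\mathcal C$. It therefore has the LLP, and it is RFD because $\mathcal C$ is RFD \cite{Ch}. Our supply of projective algebras is the following.

\begin{theorem}[{\cite[Theorem 7.4]{LS}}]\label{cones}
For every separable $C^*$-algebra $V$, the cone $CV=C_0((0,1],V)$ is the inductive limit of a sequence of separable projective $C^*$-algebras with surjective connecting maps.
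\end{theorem}

\subsection{Property (T) and Almost Invariant States}

Throughout, $\Gamma=SL_3(\mathbb Z)$ and $S$ is a finite generating set. Since $\Gamma$ has property (T) \cite{BHV}, there is $\kappa\in(0,1]$ such that for every unitary representation $\pi$ of $\Gamma$ and every vector $\xi$,
\begin{equation}\label{T}
\kappa^2\|\xi-\xi_0\|^2\le\sum_{s\in S}\|\pi(s)\xi-\xi\|^2,
\end{equation}
where $\xi_0$ is the projection of $\xi$ onto the invariant vectors. We often apply this to representations $\xi\mapsto\theta(g)\xi\theta'(g)^*$ on the $L^2$-space of a finite von Neumann algebra. There, by polar decomposition, the invariant vectors form the closure of the bounded intertwiners.

Suppose unitaries $(u_s)_{s\in S}$ and a projection $e$ are given in a unital $C^*$-algebra. The {\it defect} of a state $\psi$ is
$$\dft(\psi)=\sum_{s\in S}\|\psi\circ\Ad u_s-\psi\|+\psi(e).$$
If the algebra is mapped unitally into another one, defects there are computed from the images of $u_s$ and $e$. For a density matrix $h$ we write
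$$\dft(h)=\sum_{s\in S}\|u_shu_s^*-h\|_1+\Tr(eh),$$
which is the defect of $\Tr(h\,\cdot)$. On a product of von Neumann algebras, a normal state has the form $\psi=\sum_i\lambda_i\psi_i$ with $\psi_i$ a normal state on the $i$th factor, and then
\begin{equation}\label{additive}
\dft(\psi)=\sum_i\lambda_i\dft(\psi_i).
\end{equation}

The next lemma is Day's convexity argument.

\begin{lemma}\label{Day}
Every state $\psi$ on a von Neumann algebra $P$ is the weak$^*$ limit of a net of normal states $\psi_i$ with $\limsup_i\dft(\psi_i)\le\dft(\psi)$.
\end{lemma}

\begin{proof}
Let $X$ be the $\ell^1$-sum of $|S|$ copies of $P_*$, and put $T\psi=(\psi\circ\Ad u_s-\psi)_{s}\in X^{**}$. Choose nets, on a common index set, of normal states $\psi_i$ and of elements $f_i\in X$ with $\|f_i\|\le\|T\psi\|$, such that $\psi_i\to\psi$ and $f_i\to T\psi$ in the weak$^*$ topologies. Then $T\psi_i-f_i\to0$ weakly in $X$. After passing to convex combinations of tails, it tends to $0$ in norm. Since also $\psi_i(e)\to\psi(e)$, the lemma follows.
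\end{proof}

\section{Covers with the WEP and the LLP}\label{sec:cover}

The first non-nuclear $C^*$-algebra with both the WEP and the LLP was built by Pisier \cite{P}, also by means of cones. The following statement is in the spirit of his work, and we claim no novelty for it. See also \cite{ES}, where inductive limits as in Theorem \ref{cones} are used to produce extensions with the WEP. Projectivity gives a short proof of the form we need.

\begin{theorem}\label{cover}
Let $R$ be a unital quotient of a separable $C^*$-algebra $W$ with the WEP. Then $R$ is a quotient of a separable unital RFD $C^*$-algebra $E$ that has both the WEP and the LLP.
\end{theorem}

\begin{proof}
We construct separable projective algebras $P_1\subseteq P_2\subseteq\cdots$ and surjections $\phi_k:P_k\to W$ with $\phi_{k+1}|_{P_k}=\phi_k$. Theorem \ref{cones} provides $P_1$ and $\phi_1$.

Suppose $P_k$ and $\phi_k$ are given, together with a finite set $F_k\subset P_k\odot\mathcal C$. By (K3), $P_k$ lies in a separable algebra $V_0$ with the WEP. Put $V=W\oplus V_0$, and let $\iota:P_k\to V$ be the embedding $a\mapsto(\phi_k(a),a)$. Write $CV$ as the limit of projective algebras $Q_j$ with surjective connecting maps. By projectivity, $\iota$ lifts to $\psi_1:P_k\to Q_1$.
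\[
\begin{tikzcd}
Q_1\arrow[two heads]{r} & Q_j\arrow[two heads]{r} & CV\arrow[two heads]{d}{ev_1}\\
P_k\arrow{u}{\psi_1}\arrow{rr}[swap]{\iota} & & V
\end{tikzcd}
\]
Let $\psi_j:P_k\to Q_j$ and $\psi_\infty:P_k\to CV$ be the resulting maps. They lift $\iota$, so they are injective. The maximal tensor product is exact, and $CV$ has the WEP. Hence for $x\in P_k\odot\mathcal C$,
$$\lim_j\|(\psi_j\otimes\mathrm{id})x\|_{Q_j\otimes_{\max}\mathcal C}=\|(\psi_\infty\otimes\mathrm{id})x\|_{CV\otimes_{\max}\mathcal C}=\|x\|_{\min}.$$
Take $P_{k+1}=Q_j$ for a large $j$, identify $P_k$ with its image, and let $\phi_{k+1}$ be the composition $Q_j\to CV\to V\to W$. Then $\phi_{k+1}$ extends $\phi_k$, and we may assume that
\begin{equation}\label{pin}
\|x\|_{P_{k+1}\otimes_{\max}\mathcal C}\le\|x\|_{\min}+1/k\qquad(x\in F_k).
\end{equation}
In each $P_i\odot\mathcal C$ fix a sequence that is dense for the projective Banach space norm. Let $F_k$ consist of the first $k$ terms of each of the first $k$ sequences.

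Let $E_0=\overline{\bigcup P_k}$. The maximal norm can only decrease when an algebra is enlarged, while the minimal norm does not change. So \eqref{pin} shows that $(E_0,\mathcal C)$ is a nuclear pair. For the same reason $(E_0,B(\ell^2))$ is a nuclear pair, since each $P_k$ has the LLP. Thus the unitization $E_0^+$ has the WEP and the LLP, and it surjects onto $R$.

Finally, $E_0^+$ is the closure of an increasing union of RFD algebras, so it is quasidiagonal. It therefore embeds unitally into some $\prod\M_{r_i}/\bigoplus\M_{r_i}$ (see \cite[Section 7.1]{BO}). Let $E$ be its preimage in $\prod\M_{r_i}$. Then $E$ is RFD. It has the WEP and the LLP, being an extension of $E_0^+$ by a nuclear ideal.
\end{proof}

\section{A Spectral Gap for Approximate Representations}\label{sec:gap}

An approximate representation of $\Gamma$ may behave arbitrarily on a subspace of small relative dimension. Our first lemma shows that, in the irreducible case, removing one such subspace restores a spectral gap. The idea of discarding small sets with small boundary is borrowed from Kun's work on sofic approximations \cite{Ku}, and the passage to spectral projections is due to Connes \cite{Co}.

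\begin{lemma}\label{expand}
There is a constant $C\ge2/\kappa$, depending only on $S$ and $\kappa$, with the following property. Let $\omega$ be a free ultrafilter. Suppose that unitaries $u_{l,s}\in\M_{n_l}$, $s\in S$, define a representation of $\Gamma$ in the tracial ultraproduct $\prod_\omega\M_{n_l}$ whose relative commutant is trivial. Let $\epsilon>0$. Then for $\omega$-almost every $l$ there is a projection $e\in\M_{n_l}$ with $\tr(e)\le\epsilon$ such that every density matrix $h\in\M_{n_l}$ satisfies
\begin{equation}\label{gapineq}
\|h^{1/2}-n_l^{-1/2}1\|_{\HS}\le C\dft(h)^{1/2}+\epsilon.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $l$, and in this proof $\|\cdot\|$ denotes $\|\cdot\|_{\HS}$. Consider the seminorm
$$\mathcal E(x)=\Big(\sum_{s\in S}\|u_sxu_s^*-x\|^2\Big)^{1/2}\le 2\sqrt{|S|}\,\|x\|.$$
Applying \eqref{T} in the ultraproduct, we get numbers $\delta=\delta_l\ge0$ with $\lim_\omega\delta_l=0$ such that every contraction $y\in\M_n$ satisfies
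\begin{equation}\label{bounded}
\kappa\|y-\tr(y)1\|\le\mathcal E(y)+\delta\sqrt n.
\end{equation}

Let $e$ have maximal rank among the projections with $\tr(e)\le1/2$ and $\mathcal E(e)^2\le\kappa^2\Tr(e)/8$. Since $\|e-\tr(e)1\|^2\ge\Tr(e)/2$, inequality \eqref{bounded} gives $\tr(e)\le8\delta^2/\kappa^2$. So we may assume $\tr(e)\le\min(\epsilon,1/4)$ and $4\delta/\kappa\le\epsilon$.

For a projection $f$ we have $\|ufu^*-f\|^2=2\Tr(f)-2\Tr(ufu^*f)$. Hence $\mathcal E(e+f)^2\le\mathcal E(e)^2+\mathcal E(f)^2$ when $ef=0$. By maximality of $e$,
\begin{equation}\label{small}
\mathcal E(f)^2\ge\kappa^2\Tr(f)/8\quad\text{whenever } ef=0 \text{ and }\tr(f)\le1/4.
\end{equation}

Let $z$ be self-adjoint with orthonormal eigenbasis $(\zeta_i)$ and eigenvalues $\lambda_i$. For a unitary $u$ and a real function $\phi$,
\begin{equation}\label{joint}
\|u\phi(z)u^*-\phi(z)\|^2=\sum_{i,j}|\langle u\zeta_j,\zeta_i\rangle|^2\,|\phi(\lambda_i)-\phi(\lambda_j)|^2.
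\end{equation}
In particular, $\mathcal E(\phi(z))\le\mathcal E(z)$ when $\phi$ is $1$-Lipschitz. Now suppose that $z\ge0$, $ez=0$, and $z$ has rank at most $n/4$. Let $f_t$ be the spectral projection of $z^2$ for $(t,\infty)$. Then $\int_0^\infty\Tr(f_t)\,dt=\|z\|^2$. By \eqref{joint} and the Cauchy--Schwarz inequality,
$$\int_0^\infty\|uf_tu^*-f_t\|^2dt=\sum_{i,j}|\langle u\zeta_j,\zeta_i\rangle|^2|\lambda_i^2-\lambda_j^2|\le2\|z\|\,\|uzu^*-z\|.$$
Integrating \eqref{small}, we obtain
\begin{equation}\label{cheeger}
\|z\|\le C_1\mathcal E(z),\qquad C_1=16\sqrt{|S|}/\kappa^2.
\end{equation}

Let $h$ be a density matrix, $x=h^{1/2}$ and $\beta=\dft(h)^{1/2}$. The Powers--St{\o}rmer inequality gives $\mathcal E(x)\le\beta$, and $\|ex\|^2=\Tr(eh)\le\beta^2$. So $x'=(1-e)x(1-e)$ satisfies
$$\|x-x'\|\le2\beta,\qquad\mathcal E(x')\le C_0\beta,\qquad C_0=1+4\sqrt{|S|}.$$
Truncate $x'$ at height $r=2/\sqrt n$, writing $x'=y+z$ with $y=\min(x',r)$ and $z=(x'-r)_+$. Since $\|x'\|\le1$, the rank of $z$ is at most $n/4$. Thus \eqref{cheeger} applies to $z$, and \eqref{bounded} applies to $y/r$. We find
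$$\|x-\tr(y)1\|\le\gamma:=(2+C_0C_1+C_0/\kappa)\beta+2\delta/\kappa.$$
Since $\|x\|=1$ and $\tr(y)\ge0$, it follows that $\|x-n^{-1/2}1\|\le2\gamma$. This is \eqref{gapineq} with $C=2(2+C_0C_1+C_0/\kappa)$.
\end{proof}

\begin{remark}\label{exact}
If the $u_s$ come from an irreducible representation of $\Gamma$ on $\mathbb C^n$, then \eqref{gapineq} holds with $e=0$ and $\epsilon=0$. To see this, apply \eqref{T} directly to $h^{1/2}$ and use $C\ge 2/\kappa$.
\end{remark}

By an {\it expanding sequence} we mean a sequence of unitaries $(u_{k,s})_{s\in S}$ and projections $e_k$ in $\M_{n_k}$ such that
\begin{enumerate}
\item[(E1)] $\tr(e_k)\to0$, and for each group word $w$ in the letters $S$, $\tr(w(u_k))$ tends to $1$ if $w$ is trivial in $\Gamma$ and to $0$ otherwise;
\item[(E2)] $(u_k,e_k)$ satisfies \eqref{gapineq} with $\epsilon=1/k$.
\end{enumerate}

For the rest of this section we fix an expanding sequence. We put $\Pi=\prod\M_{n_k}$ and $\mathcal K=\bigoplus\M_{n_k}$, and we let $u_s=(u_{k,s})_k$ and $e=(e_k)_k$. We also fix a separable unital subalgebra $D\subseteq\Pi$ containing the $u_s$. We assume that $\tau(a)=\lim_k\tr(a_k)$ exists for all $a\in D$, and that the GNS representation $\pi_\tau$ generates a factor.

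The next lemma is essentially due to Brown \cite{Br}.

\begin{lemma}\label{Brown}
There is a separable subalgebra $A_0\subseteq\Pi$ with the WEP that contains $D$, $\mathcal K$ and $e$, and in which $D$ is dense for the seminorm $\limsup_k\|a_k\|_2$. In particular, $\tau(a)=\lim_k\tr(a_k)$ exists for all $a\in A_0$, and $\pi_\tau(A_0)''=\pi_\tau(D)''$.
\end{lemma}

\begin{proof}
Let $\hat D$ be the closure of $D$ in $\Pi$ for this seminorm. It is a $C^*$-algebra containing the ideal $\mathcal J=\{a\in\Pi:\|a_k\|_2\to0\}$. Fix a tracial ultraproduct $\mathcal M$ of the $\M_{n_k}$. The image of $D$ generates a copy $M_D\subseteq\mathcal M$ of $\pi_\tau(D)''$, and $\hat D$ maps into $M_D$ with kernel $\mathcal J$.

This map is onto. Indeed, given a contraction $x\in M_D$, choose contractions $a^i\in D$ whose images are within $2^{-i}$ of $x$ in $2$-norm. Choose $k_1<k_2<\cdots$ so that $\|a^i_k-a^{i+1}_k\|_2<2^{1-i}$ for $k\ge k_i$, and set $a_k=a^i_k$ for $k_i\le k<k_{i+1}$. Then $a\in\hat D$ and $a$ maps to $x$.

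Hence $\hat D^{**}=\mathcal J^{**}\oplus M_D^{**}$. Combine the canonical map $\Pi\to\mathcal J^{**}$ with the composition of $\Pi\to\mathcal M$ and the trace-preserving conditional expectation onto $M_D$. This gives a unital completely positive map $\Pi\to\hat D^{**}$ that is the identity on $\hat D$. So $\hat D$ has the WEP by (K2), and (K3) provides $A_0$.
\end{proof}

Fix such an $A_0$, and put $c=\min(\kappa^2,1/(4C^2))$.

\begin{lemma}\label{gap}
Let $P$ be a von Neumann algebra and $\rho:A_0\to P$ a unital $*$-homomorphism that vanishes on $\mathcal K$ and generates a factor. Suppose $P$ has a normal state of defect less than $c$. Then $\rho$ is quasi-equivalent to $\pi_\tau$, and $P$ has a normal state invariant under all $\Ad\rho(u_s)$.
\end{lemma}

\begin{proof}
Let $a\in A_0$ be a contraction. By (E2), each density matrix $h\in\M_{n_k}$ satisfies
$$\|h-n_k^{-1}1\|_1\le2\|h^{1/2}-n_k^{-1/2}1\|_{\HS}\le2C\dft(h)^{1/2}+2/k.$$
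By \eqref{additive} and concavity, a normal state $\chi=\sum_k\lambda_k\Tr(h_k\,\cdot)$ on $\Pi$ therefore satisfies
$$\Big|\chi(a)-\sum_k\lambda_k\tr(a_k)\Big|\le2C\dft(\chi)^{1/2}+2\sum_k\lambda_k/k.$$
Now let $\chi$ be any state on $\Pi$ that vanishes on $\mathcal K$, and approximate it by normal states as in Lemma \ref{Day}. Each weight $\lambda_k$ tends to $0$ along the net, so
\begin{equation}\label{neartrace}
\|\chi|_{A_0}-\tau\|\le2C\dft(\chi)^{1/2}.
\end{equation}

Let $\psi$ be a normal state on $P$ with $\dft(\psi)<c$. Let $\Phi:\Pi\to A_0^{**}$ be as in (K2), and let $\bar\rho:A_0^{**}\to P$ be the normal extension of $\rho$. The state $\chi=\psi\circ\bar\rho\circ\Phi$ extends $\psi\circ\rho$, so it vanishes on $\mathcal K$. Since $\Phi$ is a bimodule map, $\dft(\chi)\le\dft(\psi)$. By \eqref{neartrace}, $\|\psi\circ\rho-\tau\|\le1$, and so these two states are not disjoint. Both $\rho$ and $\pi_\tau$ are factor representations, hence they are quasi-equivalent.

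By (E1), the unitaries $\rho(u_s)$ now define a representation of $\Gamma$. Let $\xi$ be the vector representing $\psi$ in the positive cone of the standard form of $P$, and let $J_P$ be the modular conjugation. By the Powers--St{\o}rmer inequality in the form \cite[Lemma 2.10]{Ha},
$$\sum_{s\in S}\|\rho(u_s)J_P\rho(u_s)J_P\,\xi-\xi\|^2\le\dft(\psi)<\kappa^2.$$
By \eqref{T}, some unit vector is fixed by all $\rho(u_s)J_P\rho(u_s)J_P$. Its vector state is the required normal state.
\end{proof}

We now collect all the representations to which Lemma \ref{gap} does not apply, and cover them by a single algebra.

\begin{proposition}\label{witness}
There are a unital $C^*$-algebra $R$, a unital $*$-homomorphism $\alpha:A_0\to R$ vanishing on $\mathcal K$, and a surjection $q:E\to R$ from a separable unital RFD algebra with the WEP and the LLP, such that the following hold.
\begin{enumerate}
\item[(i)] No state on $R$ has defect $0$.
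\item[(ii)] Let $P$ be a QWEP von Neumann algebra with separable predual, and let $\rho:A_0\to P$ be a unital $*$-homomorphism that vanishes on $\mathcal K$ and generates a factor. Then either $\rho=\tilde\rho\circ\alpha$ for some $*$-homomorphism $\tilde\rho:R\to P$, or $\rho$ is quasi-equivalent to $\pi_\tau$ and $P$ has a normal state invariant under all $\Ad\rho(u_s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider, up to isomorphism, the pairs $(P,\rho)$ as in (ii) for which every normal state on $P$ has defect at least $c$. Such pairs exist. For example, take $\pi_\tau:A_0\to B(L^2(A_0,\tau))$ and use Lemma \ref{gap}: here $\Gamma$ acts by a multiple of its regular representation, which commutes with no nonzero trace class operator.

Let $\mathcal R$ be the product of all these $P$, and let $\alpha$ be the product of the maps $\rho$. By \eqref{additive} and Lemma \ref{Day}, every state on $\mathcal R$ has defect at least $c$. By weak$^*$ compactness, there is a finite set $F\subset\mathcal R$ for which no state $\psi$ on $\mathcal R$ satisfies
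$$\psi(\alpha(e))=0\quad\text{and}\quad\psi(\alpha(u_s)x\alpha(u_s)^*)=\psi(x)\qquad(x\in F,\ s\in S).$$
By (K4), $\mathcal R$ is QWEP. So by (K3), some subalgebra $R\subseteq\mathcal R$ containing $F$ and $\alpha(A_0)$ is a quotient of a separable algebra with the WEP. Theorem \ref{cover} gives $E$ and $q$.

Statement (i) holds because states on $R$ extend to $\mathcal R$. In (ii), if $(P,\rho)$ is one of the pairs above, we take a coordinate projection for $\tilde\rho$. Otherwise Lemma \ref{gap} applies.
\end{proof}

\section{Two Sequences of Matrices}\label{sec:seq}

For a prime $l$, let $\sigma_l$ be the representation of $\Gamma$ on the functions of mean zero on the projective plane over $\mathbb Z/l$. We write it in real orthogonal matrices of size $m_l=l^2+l$. It is irreducible because the action is doubly transitive. A nontrivial $g\in\Gamma$ is not a scalar modulo large $l$, and then it fixes at most $l+2$ points. So $\tr(\sigma_l(g))\to0$.

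Fix a free ultrafilter $\omega$ on the primes, and let $(\mathcal N,\tau)$ be the tracial ultraproduct of the $\M_{m_l}$. The $\sigma_l$ embed $M=L\Gamma$ into $\mathcal N$, and \eqref{T} shows that $M'\cap\mathcal N=\mathbb C$. Hence every von Neumann algebra $N$ with $M\subseteq N\subseteq\mathcal N$ is a II$_1$ factor.

Given such an $N$, let $\Theta$ be the set of all unital normal $*$-homomorphisms $\theta:M\to p\M_d(N)p$, with $d\ge1$ and $p\in\M_d(N)$ a nonzero projection, such that
\begin{enumerate}
\item[(a)] $\theta(M)'\cap p\M_d(N)p=\mathbb Cp$;
\item[(b)] no nonzero $y\in p\M_{d,1}(N)$ satisfies $\theta(a)y=ya$ for all $a\in M$.
\end{enumerate}

The set $\Theta$ is not empty. Indeed, $g\mapsto\sigma_2(g)\otimes g$ extends to a normal homomorphism $M\to\M_6(N)$. For odd $l$, the representation $\sigma_2\otimes\sigma_l$ is irreducible, because $\Gamma$ surjects onto $SL_3(\mathbb Z/2)\times SL_3(\mathbb Z/l)$. It is also inequivalent to $\sigma_l$. So (a) and (b) follow from \eqref{T}.

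\begin{lemma}\label{closed}
We can choose $N$, with separable predual, so that every $\theta\in\Theta$ also satisfies {\rm (a)} and {\rm (b)} with $\mathcal N$ in place of $N$.
\end{lemma}

\begin{proof}
This is a L\"owenheim--Skolem argument. Let $N_1=M$. Given $N_i$ with separable predual, fix a countable $2$-norm dense subset of its unit ball. For a finite tuple $a$ from this subset, consider the families of joint $*$-moments of $(a,y)$, where $y$ runs over the tuples of contractions in $\mathcal N$ of a given length. They form a separable metrizable space, so countably many $y$ give a dense subset of it. Adjoin these $y$ to $N_i$, for all $a$ and all lengths, to obtain $N_{i+1}$. Put $N=(\bigcup N_i)''$.

Moments of contractions are uniformly continuous in $2$-norm. So by Kaplansky's density theorem, for all finite tuples $a$ in $N$ and $y$ in $\mathcal N$, the $*$-moments of $(a,y)$ are limits of those of $(a,y_i)$ with $y_i$ in $N$.

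Let $\theta\in\Theta$, and let $y\in p\M_d(\mathcal N)p$ have trace zero and commute with $\theta(M)$. Apply the above to the matrix entries of $p$, $\theta(s)$ and $y$. We obtain $y_i\in p\M_d(N)p$ whose traces tend to $0$, such that $\|y_i\|_2\to\|y\|_2$ and $\|\theta(s)y_i\theta(s)^*-y_i\|_2\to0$ for $s\in S$. By (a) and \eqref{T}, $\|y_i\|_2\to0$, so $y=0$. In the same way, an intertwiner $y\in p\M_{d,1}(\mathcal N)$ yields almost invariant vectors $y_i\in p\M_{d,1}(N)$. By (b) and \eqref{T} they tend to $0$, so $y=0$.
\end{proof}

Fix such an $N$. Choose $\theta_1,\theta_2,\ldots\in\Theta$ so that, for each $d$, the corresponding tuples $(p,(\theta(s))_{s\in S})$ are $2$-norm dense among all those coming from $\Theta$. Say $\theta_j$ maps into $p^j\M_{d_j}(N)p^j$. Lift $p^j$ to projections $p^j_l\in\M_{d_j}(\M_{m_l})$, of rank $n^j_l$. Lift $\theta_j(s)$ to unitaries
$$u^j_{l,s}\in p^j_l\M_{d_j}(\M_{m_l})p^j_l\cong\M_{n^j_l}.$$
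Note that $\lim_\omega n^j_l/m_l>0$. Let $D_1\subseteq\prod_l\M_{m_l}$ be a separable unital subalgebra whose image in $\mathcal N$ is a weakly dense subalgebra of $N$. We choose it to contain the sequences $(\sigma_l(s))_l$ and the matrix entries of all $(p^j_l)_l$ and $(u^j_{l,s})_l$.

Let $j(1),j(2),\ldots$ take every positive integer value infinitely often. We now choose primes $l_1<l_2<\cdots$. From here on the index $k$ refers to this subsequence, and we abbreviate
$$m_k=m_{l_k},\qquad v_{k,s}=\sigma_{l_k}(s),\qquad n_k=n^{j(k)}_{l_k},\qquad u_{k,s}=u^{j(k)}_{l_k,s}.$$

\begin{lemma}\label{levels}
The primes $l_k$, and projections $e_k\in\M_{n_k}$, can be chosen so that
\begin{enumerate}
\item[(i)] $\tr(b_{l_k})\to\lim_\omega\tr(b_l)$ for all $b\in D_1$;
\item[(ii)] $(u_k,e_k)$ and $(v_k,0)$ are expanding sequences;
\item[(iii)] every contraction $y\in\M_{n_k,m_k}$ satisfies
$$\kappa^2\|y\|_{\HS}^2\le\sum_{s\in S}\|u_{k,s}yv_{k,s}^*-y\|_{\HS}^2+m_k/k;$$
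\item[(iv)] $\min(n_{k+1},m_{k+1})>4\max(n_k,m_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose the $l_k$ inductively. At step $k$ we impose finitely many conditions, each of which holds for $\omega$-almost every $l$. This is clear for (iv). For (i), we ask for accuracy $1/k$ on the first $k$ terms of a dense sequence in $D_1$. For (E1), we ask for accuracy $1/k$ on words of length at most $k$; this is possible because $\theta_{j(k)}$ preserves normalized traces. The projection $e_k$ and condition (E2) for $u_k$ come from Lemma \ref{expand}, which applies by Lemma \ref{closed}. For $v_k$ we use Remark \ref{exact}.

Suppose (iii) failed for $\omega$-almost every $l$, and put $j=j(k)$. The offending contractions would define an element of $p^j\M_{d_j,1}(\mathcal N)$ violating \eqref{T} for the representation $y\mapsto\theta_j(g)yg^{-1}$, which has no nonzero invariant vectors by Lemma \ref{closed}.
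\end{proof}

We apply Section \ref{sec:gap} to both sequences. For the first one, let $D=C^*(u_s:s\in S)$. We obtain $A_0\subseteq\Pi=\prod\M_{n_k}$ and a $*$-homomorphism $a\mapsto\dot a$ from $A_0$ onto a weakly dense subalgebra of $M$, with $\dot u_s=s$.

For the second one, let $D$ consist of the sequences of transposes $(b_{l_k}^{\,t})_k$ with $b\in D_1$. It contains $v_s=(v_{k,s})_k$, since $v_{k,s}^{\,t}=v_{k,s}^*$. We obtain $B_0\subseteq\Pi'=\prod\M_{m_k}$ and a $*$-antihomomorphism $b\mapsto b^\circ$ from $B_0$ onto a weakly dense subalgebra of $N$, with $v_s^\circ=s^{-1}$. We put $\mathcal K'=\bigoplus\M_{m_k}$.

Each unital normal $\theta:M\to p\M_d(N)p$ gives a representation of $A_0\otimes_{\max}B_0$,
$$\pi_\theta(a\otimes b)\eta=\theta(\dot a)\,\eta\,b^\circ,\qquad\eta\in p\M_{d,1}(L^2(N)).$$
When $\theta$ is the inclusion $M\subseteq N$, we denote this representation by $\pi_0$. It is irreducible because $M'\cap N=\mathbb C$. Below we identify $\mathbb C^n\otimes\mathbb C^m$ with $\M_{n,m}$, so that $(a\otimes b)\xi=a\xi b^t$.

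\begin{lemma}\label{models}
For every $\theta\in\Theta$, the representation $\pi_\theta$ of $A_0\otimes_{\max}B_0$ is min-continuous.
\end{lemma}

\begin{proof}
It suffices to show that the vector functionals at a dense set of vectors are min-continuous.

First let $\theta=\theta_j$. Take $\eta\in\M_{d_j,1}(D_1)$, and let $\dot\eta$ be its image in $\M_{d_j,1}(N)$. For $k$ with $j(k)=j$, put $\eta_k=p^j_{l_k}\eta_{l_k}\in\M_{n_k,m_k}$. The formula
$$\varphi_k(a\otimes b)=m_k^{-1}\Tr(\eta_k^*a_k\eta_kb_k^t)$$
defines a bounded sequence of positive functionals on $A_0\otimes_{\min}B_0$. Suppose $a$ is a $*$-polynomial in the $u_s$ and $b$ comes from $D_1$. Then Lemma \ref{levels}(i) gives
$$\varphi_k(a\otimes b)\to\langle\pi_\theta(a\otimes b)p^j\dot\eta,\,p^j\dot\eta\rangle$$
as $k\to\infty$ with $j(k)=j$. The same then holds for all $a\in A_0$ and $b\in B_0$, by the density statement in Lemma \ref{Brown} and the bound $n_k\le d_jm_k$. So $\pi_{\theta_j}$ is min-continuous.

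For a general $\theta\in\Theta$, choose $j_i$ with $p^{j_i}\to p$ and $\theta_{j_i}(s)\to\theta(s)$ in $2$-norm. All these maps preserve normalized traces, so $\theta_{j_i}(a)\to\theta(a)$ in $2$-norm for every $a\in M$. For $\eta\in\M_{d,1}(N)$, the vector functionals of $\pi_{\theta_{j_i}}$ at $p^{j_i}\eta$ are bounded and converge pointwise to that of $\pi_\theta$ at $p\eta$.
\end{proof}

The next lemma says that the same matrices stay away from $\pi_0$.

\begin{lemma}\label{apart}
No state $\varphi$ on $\Pi\otimes_{\min}\Pi'$ vanishes on $e\otimes1$, $\mathcal K\otimes1$ and $1\otimes\mathcal K'$ and satisfies $\varphi(u_s\otimes v_s)=1$ for all $s\in S$.
\end{lemma}

\begin{proof}
Suppose $\varphi$ is such a state. Let $z_K\in\mathcal K$ and $z_K'\in\mathcal K'$ be the units of the first $K$ summands. Then $\varphi$ vanishes on the positive element
$$\Delta_K=\sum_{s\in S}|1-u_s\otimes v_s|^2+e\otimes1+z_K\otimes1+1\otimes z_K',$$
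which is therefore not invertible. Since $\Pi\otimes_{\min}\Pi'\subseteq\prod_{k,k'}\M_{n_k}\otimes\M_{m_{k'}}$, there are indices $k,k'$ and a unit vector $\xi\in\M_{n_k,m_{k'}}$ with $\langle\Delta_K\xi,\xi\rangle<1/K$. Then $k,k'>K$, and
\begin{equation}\label{almost}
\|u_{k,s}\xi v_{k',s}^*-\xi\|_{\HS}\le K^{-1/2},\qquad\Tr(e_k\xi\xi^*)\le1/K.
\end{equation}
As $K\to\infty$, the defects of the density matrices $\xi\xi^*$ and $\xi^*\xi$ tend to $0$. By (E2),
\begin{equation}\label{flat}
\big\||\xi^*|-n_k^{-1/2}1\big\|_{\HS}\to0,\qquad\big\||\xi|-m_{k'}^{-1/2}1\big\|_{\HS}\to0.
\end{equation}
So for large $K$ the rank of $\xi$ is at least $n_k/2$ and at least $m_{k'}/2$. Thus $1/2\le n_k/m_{k'}\le2$, and Lemma \ref{levels}(iv) forces $k=k'$.

Let $\xi=y|\xi|$ be the polar decomposition. By \eqref{flat}, $\|\xi-m_k^{-1/2}y\|_{\HS}\to0$. Together with \eqref{almost}, this gives
$$m_k^{-1}\|y\|_{\HS}^2\to1,\qquad m_k^{-1}\|u_{k,s}yv_{k,s}^*-y\|_{\HS}^2\to0,$$
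contradicting Lemma \ref{levels}(iii).
\end{proof}

\section{A Pair with Exactly Two Norms}\label{sec:two}

We can now prove our main theorem.

\begin{theorem}\label{main}
There are separable unital RFD $C^*$-algebras $A$ and $B$ with the WEP such that $J(A,B)\cong\mathbb K(\ell^2)$. In particular, $A\odot B$ has exactly two $C^*$-norms.
\end{theorem}

\begin{proof}
Apply Proposition \ref{witness} to $A_0$ and to $B_0$, obtaining $(R,\alpha,E,q)$ and $(R',\alpha',E',q')$. Define the pullbacks
\begin{align*}
A&=\{(a,x)\in A_0\oplus E:\alpha(a)=q(x)\},\\
B&=\{(b,y)\in B_0\oplus E':\alpha'(b)=q'(y)\}.
\end{align*}
They are separable, unital and RFD. The ideal $I=0\oplus\ker q$ of $A$ has the WEP and the LLP, and $A/I=A_0$. Hence $A$ has the WEP. The same holds for $I'=0\oplus\ker q'$ and $B$. We regard the representations $\pi_\theta$ and $\pi_0$ as representations of $A\otimes_{\max}B$.

We first show that $\pi_0$ is not min-continuous. Suppose it is. Then its vector state at $1\in L^2(N)$ extends to a state on
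$$(\Pi\oplus E)\otimes_{\min}(\Pi'\oplus E'),$$
which is a direct sum of four algebras. Choose contractions $\tilde u_s=(u_s,x_s)\in A$ and $\tilde v_s=(v_s,y_s)\in B$, and a positive element $\tilde e=(e,f)\in A$. The state takes the value $1$ on each contraction $\tilde u_s\otimes\tilde v_s$. It vanishes on $\tilde e\otimes1$, on $(\mathcal K\oplus\ker q)\otimes1$, and on $1\otimes(\mathcal K'\oplus\ker q')$. By positivity, each of its nonzero components has the same properties after normalization. Let $\varphi$ be one such normalized component.

By Lemma \ref{apart}, $\varphi$ cannot live on $\Pi\otimes_{\min}\Pi'$. Suppose it lives on a summand whose first factor is $E$. Then $\psi=\varphi(\,\cdot\otimes1)$ is a state on $E$ that vanishes on $\ker q$ and on $f$. The GNS vector of $\varphi$ is fixed by $x_s\otimes\tilde v_s$, and hence also by $1\otimes\tilde v_s^*\tilde v_s$. So for $x\in E$,
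$$\psi(x_s^*xx_s)=\varphi(x_s^*xx_s\otimes\tilde v_s^*\tilde v_s)=\varphi(x\otimes1)=\psi(x).$$
Thus $\psi$ induces a state of defect $0$ on $R$, contrary to Proposition \ref{witness}(i). The summands whose second factor is $E'$ are excluded in the same way. So $\pi_0$ is not min-continuous.

Now let $\pi$ be any irreducible representation of $A\otimes_{\max}B$ that is not min-continuous. We show that $\pi$ is equivalent to $\pi_0$. It acts on a separable Hilbert space $\mathcal H$, and its restrictions $\pi_A$ and $\pi_B$ are commuting factor representations.

By (K1), $(I,B)$ and $(A,I')$ are nuclear pairs. So by Lemma \ref{ideal}, $\pi$ factors through $A_0\otimes_{\max}B_0$. It is not min-continuous there either, since $A_0\otimes_{\min}B_0$ is a quotient of $A\otimes_{\min}B$. By Lemma \ref{ideal} again, $\pi_A(\mathcal K)=0$ and $\pi_B(\mathcal K')=0$.

The commutant $P=\pi_B(B)'$ is QWEP by (K4), so Proposition \ref{witness}(ii) applies to $\pi_A:A_0\to P$. Suppose $\pi_A=\tilde\rho\circ\alpha$ for some $\tilde\rho:R\to P$. Then $\tilde\rho\circ q$ and $\pi_B$ define a representation of $E\otimes_{\max}B$. This algebra equals $E\otimes_{\min}B$, because $E$ has the LLP and $B$ has the WEP. Composing with the coordinate map $A\otimes_{\min}B\to E\otimes_{\min}B$ gives $\pi$, which is a contradiction. Therefore $\pi_A$ extends to a normal representation of $M$, and $P$ has a normal state $\psi$ invariant under all $\Ad\pi_A(u_s)$. Exchanging the roles of $A$ and $B$, we see also that $\pi_B$ makes $\mathcal H$ a normal right $N$-module.

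It follows that $P$ is a type II factor. Let $h$ be the density of $\psi$ with respect to its faithful normal semifinite trace. The spectral projections of $h$ lie in $P$ and commute with the $\pi_A(u_s)$, which generate $\pi_A(A)''$. Since $\pi$ is irreducible, $h$ is a scalar, and so $P$ is finite. Thus $\mathcal H\cong p\M_{d,1}(L^2(N))$ and $P=p\M_d(N)p$ for some $d$ and $p$, and $\pi=\pi_\theta$ for a unital normal $\theta:M\to p\M_d(N)p$.

Irreducibility gives condition (a) for $\theta$. By Lemma \ref{models}, $\theta\notin\Theta$, so (b) fails. That is, some nonzero $y\in p\M_{d,1}(N)$ satisfies $\theta(a)y=ya$ for all $a\in M$. Then $\eta\mapsto y\eta$ is a nonzero intertwiner from $\pi_0$ to $\pi$, and the two representations are equivalent.

We have shown that the separable $C^*$-algebra $J(A,B)$ has exactly one irreducible representation up to equivalence, and that it is infinite-dimensional. By Rosenberg's theorem \cite{Ro}, $J(A,B)\cong\mathbb K(\ell^2)$.
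\end{proof}

\begin{remark}
Following \cite{CS}, let $\|x\|_{\M_n}$ be the supremum of $\|\pi(x)\|$ over representations of dimension at most $n$. Finite-dimensional representations of $A\otimes_{\max}B$ are min-continuous, and $A\otimes_{\min}B$ is RFD. So for the pair in Theorem \ref{main},
$$\|x\|_{\min}=\sup_n\|x\|_{\M_n},\qquad\|x\|_{\max}=\max\Big\{\sup_n\|x\|_{\M_n},\ \|\pi_0(x)\|\Big\}.$$
In other words, every element of $A\otimes_{\max}B$ whose norm is not approached in finite-dimensional representations attains it in the single representation $\pi_0$.
\end{remark}

\section{The Possible Numbers of Norms}\label{sec:count}

Tensoring with a nuclear algebra turns one example into many.

\begin{theorem}\label{lattice}
For every separable nuclear $C^*$-algebra $Z$, there are separable $C^*$-algebras $A_Z$ and $B$ such that the $C^*$-norms on $A_Z\odot B$ are in order-reversing bijection with the ideals of $Z$.
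\end{theorem}

\begin{proof}
Take $A$ and $B$ from Theorem \ref{main}, and put $A_Z=Z\otimes A$. Since $Z$ is nuclear, the map $A_Z\otimes_{\max}B\to A_Z\otimes_{\min}B$ is the map
$$Z\otimes(A\otimes_{\max}B)\to Z\otimes(A\otimes_{\min}B).$$
Since $Z$ is exact, its kernel is $Z\otimes J(A,B)\cong Z\otimes\mathbb K(\ell^2)$. This algebra has the same ideal lattice as $Z$.
\end{proof}

\begin{corollary}\label{count}
A cardinal $\mathfrak n$ is the number of $C^*$-norms on the tensor product of two separable $C^*$-algebras if and only if $1\le\mathfrak n\le\aleph_0$ or $\mathfrak n=2^{\aleph_0}$.
\end{corollary}

\begin{proof}
For a separable pair, the $C^*$-norms form a compact metrizable space under pointwise convergence. Such a space is countable or has cardinality $2^{\aleph_0}$.

For the converse, a nuclear pair gives $\mathfrak n=1$, and $Z=C[0,1]$ in Theorem \ref{lattice} gives $\mathfrak n=2^{\aleph_0}$. Put $Z_2=\mathbb K(\ell^2)$ and $Z_{n+1}=Z_n^+\otimes\mathbb K(\ell^2)$. A stable algebra has no nonzero unital quotient, so every proper ideal of $Z_n^+$ lies in $Z_n$. Thus $Z_n\cong Z_n\otimes\mathbb K(\ell^2)$ is the largest proper ideal of $Z_{n+1}$. By induction, $Z_n$ is an AF-algebra whose ideals form a chain with $n$ elements. The ideals of $Z_\infty=\overline{\bigcup Z_n}$ are $0,Z_2,Z_3,\ldots$ and $Z_\infty$. Applying Theorem \ref{lattice} to these algebras gives all the remaining values.
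\end{proof}

\begin{remark}
The algebras in Theorem \ref{main} are not simple. They are also not exact, since an exact $C^*$-algebra with the WEP is nuclear. We do not know whether a pair of simple, or of exact, $C^*$-algebras can have exactly two $C^*$-norms.
\end{remark}

\end{document}
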